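# Polymers, Liouville measures and exponential integrals are generalized gamma convolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of Prékopa's theorem for Thorin's class: a natural class of zero-free holomorphic functions of several variables is preserved when one variable is integrated out. It follows that the partition function of any finite directed acyclic network with independent generalized gamma convolution (GGC) weights is a GGC. The same holds for the one-dimensional stochastic heat equation with arbitrary initial data, for marginals of the critical two-dimensional stochastic heat flow, and for the mass of the Liouville measure. All these laws are therefore infinitely divisible, selfdecomposable and unimodal. We also solve Bondesson's multiplication problem for extended GGCs, find the sharp threshold $H=1/2$ for exponential integrals of fractional Brownian motion, and treat a large class of exponential integrals of Lévy processes.

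## 1. Introduction

A *generalized gamma convolution* (GGC) is a weak limit of finite sums of independent gamma variables. Allowing differences as well gives Thorin's class $T(\mathbb R)$ of *extended* GGCs. We use these terms both for laws and for random variables. The following facts are classical [B92].

* $T(\mathbb R)$ consists of the laws whose characteristic function has the form
$$\exp\Big(-icy-\frac{by^2}{2}-\int\Big[\log\Big(1-\frac{iy}{\tau}\Big)+\frac{i\tau y}{1+\tau^2}\Big]U(d\tau)\Big),\tag{1}$$
where $c\in\mathbb R$, $b\ge0$, and $U$ is any positive measure on $\mathbb R\setminus\{0\}$ with $\int\log(1+\tau^{-2})\,U(d\tau)<\infty$.
* The GGCs are the laws in $T(\mathbb R)$ carried by $[0,\infty)$. They include nonnegative constants, lognormal laws, and the Pareto laws $e^E$ with $E$ exponential.
* Every law in $T(\mathbb R)$ is selfdecomposable. It is therefore infinitely divisible and, unless degenerate, has a unimodal density [Sa].

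Behme, Maejima, Matsui and Sakuma [BMMS] asked when the exponential integral
$$V=\int_{(0,\infty)}e^{-\xi_{t-}}\,d\eta_t$$
belongs to these classes. The difficulty is that $V$ is a sum of dependent terms.

### Previously known results

In [BMMS], $V$ is written as a scalar perpetuity $B_0+A_0(B_1+A_1(\cdots))$ whose multipliers have hyperbolically completely monotone (HCM) densities.

Bondesson [B15] then proved that the product of any two independent GGCs is a GGC, and Behme and Bondesson [BB] applied this to $V$. Bondesson asked for a version of his theorem for extended GGCs. He proved the symmetric case, and Kloster [K] recently proved the case of a multiplier with an HCM density. Proofs of Bondesson's conjecture that $Y^q$ is a GGC whenever $Y$ is a GGC and $q\ge1$ were announced in 2026 by Sjödin [S26] and by Wang and Yin [WY].

These closure theorems concern one variable at a time. They handle expressions built from independent pieces in which each variable occurs once. They do not cover the bridge network $W_1W_2+W_3W_4+W_1W_5W_4$, products of random matrices, or integrals over a planar Gaussian field. For Gaussian multiplicative chaos, exact laws are known in special geometries such as the interval [RZ].

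For independent Lévy processes, $V$ is selfdecomposable when $\xi$ has no positive jumps [BLM]. If $\xi_t=t$ and $V$ converges, then $V\in T(\mathbb R)$ exactly when $\eta$ has completely monotone jumps [BMS]. Further examples in $T(\mathbb R)$ appear in [BMMS, BB, K].

### New results

**Theorem A.** *Take a finite directed acyclic graph. Attach a GGC variable $W_e$ to each edge and a variable $\eta_u\in T(\mathbb R)$ to each vertex, all independent. Put*
$$Z_v=\sum_u\eta_u\sum_{\text{paths }\pi:\,u\to v}\ \prod_{e\in\pi}W_e ,$$
*where the empty path has weight $1$. Then $\sum_v a_vZ_v\in T(\mathbb R)$ for all $a_v\ge0$. In particular, this sum is a GGC if all $\eta_u\ge0$.*

Bondesson's product theorem is the case of two edges in series.

**Corollary B.**

1. *A variable $Y\ge0$ satisfies $XY\in T(\mathbb R)$ for every independent $X\in T(\mathbb R)$ if and only if $Y$ is a GGC.*
2. *Let $M_j$ be $d\times d$ matrices with GGC entries and $B_j$ vectors with entries in $T(\mathbb R)$, all entries independent. If $\sum_{j\ge0}M_1\cdots M_jB_j$ converges in law, then every nonnegative linear combination of its coordinates lies in $T(\mathbb R)$.*
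3. *Let $\mathcal Z(t,x;y)$ solve $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\dot W$ on $\mathbb R$, with space-time white noise and initial value $\delta_y$. For $t>0$ and Radon measures $\mu,\nu\ge0$, the variable $\iint\mathcal Z(t,x;y)\,\mu(dy)\nu(dx)$ is a GGC whenever it is a.s. finite.*
4. *For the critical two-dimensional stochastic heat flow and nonnegative $\varphi,\psi\in C_c(\mathbb R^2)$, the variable $\iint\varphi(x)\psi(y)\,\mathscr Z^{\vartheta}_{s,t}(dx,dy)$ is a GGC.*
5. *The limit of the normalized partition function of the directed polymer on $\mathbb Z^d$ in an i.i.d. Gaussian environment is a GGC. In particular, it has a unimodal density whenever it is nonconstant.*

Part 1 solves Bondesson's problem. Part 2 is the matrix form of the perpetuity lemma of [BMMS], with the HCM and symmetry hypotheses removed.

Call a centred Gaussian vector a *free field* if its inverse covariance matrix has nonpositive off-diagonal entries and nonnegative row sums, or if it is a weak limit of such vectors. A process is a free field if all its finite-dimensional marginals are. Examples include discrete Gaussian free fields with Dirichlet boundary conditions, Brownian bridges and Ornstein–Uhlenbeck processes.

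**Theorem C.**

1. *Let $h$ be a free field in $\mathbb R^n$, and let $Y_1,\dots,Y_n$ be GGCs independent of each other and of $h$. Then $\sum_jY_je^{h_j}$ is a GGC.*
2. *Let $\xi$ be a continuous Gaussian process such that $\xi-\mathbb E\xi$ is a free field. Let $\eta$ be an independent nondecreasing càdlàg process with independent GGC increments. Then $V$ is a GGC whenever it is a.s. finite.*
3. *Let $M_\gamma$, $0<\gamma\le2$, be the Liouville measure of the Dirichlet Gaussian free field in a bounded, smooth, simply connected planar domain $D$. Then $M_\gamma(O)$ is a GGC for every open $O\subseteq D$.*
4. *Let $B^H$ be fractional Brownian motion, $0<H<1$. The variable $\int e^{B^H_t}\mu(dt)$ is infinitely divisible for every finite measure $\mu\ge0$ on $[0,1]$ if and only if $H\le1/2$. In that case it is always a GGC.*

A Lévy process has *completely monotone jumps* if its Lévy measure has a density $n$ such that $n(x)$ and $n(-x)$ are completely monotone on $(0,\infty)$. Either may vanish, and the drift and Gaussian part are arbitrary.

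**Theorem D.** *Let $\xi,\eta$ be independent Lévy processes with completely monotone jumps. Suppose that $\xi$ has no positive jumps, $\mathbb E\xi_1>0$, and $\mathbb E\log^+|\eta_1|<\infty$. Then $V\in T(\mathbb R)$. If $\eta$ is a subordinator, $V$ is a GGC.*

All these statements concern one-dimensional laws. No joint infinite divisibility is claimed.

Everything rests on Theorem 3 below. Its proof uses the hyperbolic substitution of Thorin and Bondesson. For characteristic functions, the first assertion of Lemma 2 is contained in Kloster's hyperbolic Bochner–Bernstein property [K]. The new ingredient is a class of functions of several variables, together with the second assertion of that lemma, which controls the variables that are not integrated.

## 2. The integration theorem

Let $\mathbb H=\{z\in\mathbb C:\operatorname{Re}z>0\}$. Let $\mathcal C_n$ be the set of holomorphic functions on $\mathbb H^n$ with nonnegative real part. Define
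$$\mathcal P_n=\{F\text{ holomorphic and zero-free on }\mathbb H^n:\ -\partial_jF/F\in\mathcal C_n\text{ for all }j\}.$$
Thus $|F|$ is nonincreasing in each $\operatorname{Re}z_j$. These classes are preserved by taking products, fixing variables and adding dummy variables.

We use two classical facts. First, a subset of $\mathcal C_n$ that is bounded at one point is locally uniformly bounded, and hence normal. Second, each $g\in\mathcal C_1$ has a Herglotz representation
$$g(z)=ic+bz+\int_{\mathbb R}\Big[\frac1{z+i\tau}+\frac{i\tau}{1+\tau^2}\Big]U(d\tau),\tag{2}$$
with $c\in\mathbb R$, $b\ge0$, $U\ge0$ and $\int(1+\tau^2)^{-1}U(d\tau)<\infty$. In particular, $g$ is a locally uniform limit of finite sums
$$ic'+\sum_l\frac{u_l}{z+i\tau_l},\qquad c',\tau_l\in\mathbb R,\quad u_l>0.\tag{3}$$

**Lemma 1.** *Suppose $F_m\in\mathcal P_n$ converge locally uniformly on $(0,\infty)^n$ to a function that is not identically zero. Then $F_m$ converges locally uniformly on $\mathbb H^n$ to a member of $\mathcal P_n$.*

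*Proof.* Choose $y_0\in(0,\infty)^n$ at which the limit is nonzero. There is a small real box $K$ around $y_0$ such that, for large $m$, we can write $F_m=e^{-\Psi_m}$ with $\Psi_m$ holomorphic on $\mathbb H^n$ and uniformly bounded on $K$.

Suppose that $c_m=|\partial_j\Psi_m(y_0)|\to\infty$ along a subsequence. Along a further subsequence, $\partial_j\Psi_m/c_m$ converges to some $g\in\mathcal C_n$ with $|g(y_0)|=1$. Since $\Psi_m/c_m\to0$ on $K$, the integral of $g$ over every segment of $K$ in direction $j$ vanishes. Hence $g(y_0)=0$, a contradiction.

So the gradients of $\Psi_m$, and therefore the $\Psi_m$ themselves, are locally uniformly bounded. Every subsequential limit of $F_m$ lies in $\mathcal P_n$. Two such limits agree on $(0,\infty)^n$, hence everywhere. ∎

**Lemma 2.** *Fix $\rho>0$. For $t\in\mathbb R$ put $y_\pm=\sqrt{\rho^2+t^2}\pm t$. If $F\in\mathcal P_1$ and $A\in\mathcal C_1$, then*
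$$p_\rho(t)=F(y_+)\overline{F(y_-)}\qquad\text{and}\qquad a_\rho(t)=\frac{A(y_+)+\overline{A(y_-)}}{y_++y_-}$$
*are continuous positive definite functions of $t$.*

*Proof.* Continuity is clear. Since $y_+y_-=\rho^2$ and $y_+-y_-=2t$,
$$(y_++i\tau)(y_--i\tau)=\rho^2+\tau^2-2i\tau t .$$
For $u>0$, the function $(\rho^2+\tau^2-2i\tau t)^{-u}$ is positive definite in $t$. Indeed, it is a positive multiple of the characteristic function of a real multiple of a gamma variable.

For $F(z)=(z+i\tau)^{-u}$, this function is $p_\rho$. For $F(z)=Ce^{-icz}$, we have $p_\rho(t)=|C|^2e^{-2ict}$. By (3) applied to $-F'/F$, every $F\in\mathcal P_1$ is a pointwise limit of products of these two types.

For $A(z)=1/(z+i\tau)$, we have $a_\rho(t)=(\rho^2+\tau^2-2i\tau t)^{-1}$. For $A=ic$, we have $a_\rho=0$. Now apply (3) to $A$. ∎

**Theorem 3.** *Let $F\in\mathcal P_{1+n}$ and $k\in\mathbb R$. Suppose that $\int_0^\infty|F(y,z)|\,y^{k-1}dy$ is locally bounded in $z\in\mathbb H^n$. Then*
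$$G(z)=\int_0^\infty F(y,z)\,y^{k-1}dy$$
*belongs to $\mathcal P_n$.*

*Proof.* By Cauchy's formula, $F$ and its $z$-derivatives are dominated, locally in $z$, by a function integrable against $y^{k-1}dy$. So $G$ is holomorphic and can be differentiated under the integral sign.

Fix $z$ and $j$. Apply Lemma 2 to $F(\cdot,z)\in\mathcal P_1$ and $A=-(\partial_{z_j}F/F)(\cdot,z)\in\mathcal C_1$. The map $(\rho,t)\mapsto(y_+,y_-)$ is a bijection from $(0,\infty)\times\mathbb R$ onto $(0,\infty)^2$, with Jacobian $2\rho/\sqrt{\rho^2+t^2}$. Therefore
$$|G|^2=\int_0^\infty2\rho^{2k-1}\int_{\mathbb R}\frac{p_\rho(t)}{\sqrt{\rho^2+t^2}}\,dt\,d\rho .\tag{4}$$
Similarly,
$$\begin{aligned}-2\operatorname{Re}\big(\overline G\,\partial_jG\big)&=\iint\big(A(y)+\overline{A(y')}\big)F(y,z)\overline{F(y',z)}\,(yy')^{k-1}\,dy\,dy'\\&=\int_0^\infty4\rho^{2k-1}\int_{\mathbb R}a_\rho(t)\,p_\rho(t)\,dt\,d\rho .\end{aligned}\tag{5}$$
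Both double integrals converge absolutely, so the inner integrals do for almost every $\rho$.

By Bochner's theorem, a continuous positive definite function $q$ satisfies $\int q(t)e^{-rt^2}dt\ge0$ for every $r>0$, with strict inequality if $q(0)>0$. We have $p_\rho(0)=|F(\rho,z)|^2>0$ and
$$(\rho^2+t^2)^{-1/2}=\pi^{-1/2}\int_0^\infty r^{-1/2}e^{-r(\rho^2+t^2)}dr .$$
So the inner integral in (4) is strictly positive, and $G(z)\ne0$.

Taking $q=a_\rho p_\rho$ and letting $r\downarrow0$ shows that the inner integral in (5) is nonnegative. Dividing (5) by $2|G|^2$ gives $\operatorname{Re}(-\partial_jG/G)\ge0$. ∎

## 3. A class of random vectors, and the proof of Theorem A

Let $\mathcal T_n$ be the class of random vectors $X\in\mathbb R^n$ whose characteristic function, restricted to $(0,\infty)^n$, extends to a member of $\mathcal P_n$.

**Theorem 4.**

(a) *$\mathcal T_n$ is closed under weak limits.*

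(b) *If $X\in\mathcal T_n$ and $X'\in\mathcal T_m$ are independent, then $(X,X')\in\mathcal T_{n+m}$.*

(c) *If $X\in\mathcal T_n$ and $A$ is a deterministic $m\times n$ matrix with nonnegative entries, then $AX\in\mathcal T_m$.*

(d) *$\mathcal T_1=T(\mathbb R)$. Moreover, every $F\in\mathcal P_1$ with $F(0+)=1$ agrees on $(0,\infty)$ with the characteristic function of a law in $T(\mathbb R)$.*

(e) *If $(X_0,\dots,X_n)\in\mathcal T_{1+n}$ and $Y$ is an independent GGC, then $(YX_0,X_1,\dots,X_n)\in\mathcal T_{1+n}$.*

*Proof.* Part (a) follows from Lemma 1, and (b) is immediate.

(c) The characteristic function of $AX$ is $\chi(A^{\mathsf T}y)$, where $\chi$ is that of $X$. If all entries of $A$ are positive, then $A^{\mathsf T}$ maps $\mathbb H^m$ into $\mathbb H^n$, and the chain rule gives the claim. The general case follows from (a).

(d) The negative logarithmic derivative of (1) is (2), so $T(\mathbb R)\subseteq\mathcal T_1$. Conversely, let $F\in\mathcal P_1$ with $F(0+)=1$, and represent $g=-F'/F$ by (2). Then
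$$-\log|F(1)|=\int_0^1\operatorname{Re}g(x)\,dx=\frac b2+\frac12\int\log(1+\tau^{-2})\,U(d\tau).$$
The last integral is therefore finite, and $U(\{0\})=0$. This justifies integrating (2) over $(0,y)$ under the integral sign, which gives (1).

(e) First let $Y$ have density $u^{k-1}e^{-u}/\Gamma(k)$. Let $\chi(z_0,z)\in\mathcal P_{1+n}$ extend the characteristic function of $X$. By Lemma 1, $\chi(u,z)$ converges as $u\downarrow0$ to a zero-free holomorphic function $\chi_0(z)$. (If $n=0$, then $\chi_0=1$.) By monotonicity, $|\chi(u,z)|\le|\chi_0(z)|$ for all $u>0$.

The function $e^{-uw}$ belongs to $\mathcal P_2$. Theorem 3 therefore gives
$$G(w,z)=\int_0^\infty\chi(u,z)e^{-uw}u^{k-1}du\in\mathcal P_{1+n}.$$
On the positive orthant, the characteristic function of $(YX_0,X_1,\dots,X_n)$ equals
$$\widetilde\chi(z_0,z)=z_0^{-k}\,G(1/z_0,z)/\Gamma(k).$$
This function is holomorphic and zero-free on $\mathbb H^{1+n}$, and it satisfies the required inequalities in the variables $z$. It remains to check the variable $z_0$.

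Fix $z$ and put $g=-\partial_wG/G\in\mathcal C_1$. As $w\to+\infty$, dominated convergence gives
$$w^kG\to\Gamma(k)\chi_0(z),\qquad -w^{k+1}\partial_wG\to\Gamma(k+1)\chi_0(z).$$
Thus $wg(w)\to k$. In the representation (2), for $w>0$,
$$w\operatorname{Re}g(w)=bw^2+\int\frac{w^2}{w^2+\tau^2}\,U(d\tau).$$
Hence $b=0$ and $U(\mathbb R)=k$. Since $g(w)\to0$, we conclude that $g(w)=\int(w+i\tau)^{-1}U(d\tau)$. Consequently
$$-\frac{\partial_{z_0}\widetilde\chi}{\widetilde\chi}=\frac k{z_0}-\frac{g(1/z_0)}{z_0^2}=\int\frac{i\tau}{1+i\tau z_0}\,U(d\tau)=\int_{\tau\ne0}\frac{U(d\tau)}{z_0-i/\tau}.$$
This has nonnegative real part, which proves (e) for gamma $Y$.

Next let $Y=\sum_{l=1}^m\theta_lY_l$, with $\theta_l>0$ and independent standard gamma variables $Y_l$. Use (c) to replace $X_0$ by $m$ identical coordinates. Multiply the $l$-th of them by $Y_l$, one at a time. Then use (c) to form the weighted sum. A general GGC is a weak limit of such $Y$, so (a) completes the proof. ∎

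**Proof of Theorem A.** Number the vertices so that every edge goes from a smaller to a larger number. Then
$$Z_v=\eta_v+\sum_{e:\,u\to v}W_eZ_u .$$
We have $Z_1=\eta_1\in\mathcal T_1$. Suppose $(Z_1,\dots,Z_{v-1})\in\mathcal T_{v-1}$. This vector is independent of $\eta_v$ and of the weights of the edges entering $v$.

For each edge $e:u\to v$, append a duplicate of the coordinate $Z_u$ by (c), and multiply it by $W_e$ by (e). Append $\eta_v$ by (b) and (d). Add up the appended coordinates by (c). This gives $(Z_1,\dots,Z_v)\in\mathcal T_v$.

By induction the whole vector lies in the class, and (c) and (d) give the theorem. ∎

## 4. Consequences

**Proof of Corollary B.**

(1) Sufficiency is Theorem A for one edge. For necessity take $X=1$.

(2) The partial sums $B_0+M_1(B_1+M_2(B_2+\cdots))$ are path sums on a layered graph. Apply Theorem A and pass to the limit.

For the remaining parts, let $Z_N(x,y)$ be the point-to-point partition function of the simple random walk polymer in an i.i.d. Gaussian environment. Its vertex weights are lognormal, and its edge weights are constant transition probabilities. Replacing each vertex by an edge puts it in the form of Theorem A. Hence
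$$\sum_{x,y}a(x)b(y)Z_N(x,y)\ \text{ is a GGC for all finitely supported }a,b\ge0.\tag{6}$$

(3) In dimension one and in the intermediate disorder scaling, the rescaled $Z_N$ converge in law to $\mathcal Z(t,x;y)$, jointly for finitely many pairs $(x,y)$ [AKQ, CSZ17]. So (6) gives the claim for finitely supported $\mu,\nu$. Since $(x,y)\mapsto\mathcal Z(t,x;y)$ is continuous in $L^2$, Riemann sums give it for compactly supported $\mu,\nu$. Monotone convergence gives the general case.

(4) By [CSZ23, Theorem 1.1], in dimension two and in the critical window, the diffusively rescaled $Z_N$ converge in law to $\mathscr Z^\vartheta_{s,t}$ as random measures in the vague topology. Their integrals against $\varphi\otimes\psi$ have the form (6).

(5) The limit is an almost sure limit of variables of the form (6). ∎

Corollary B(1) also gives a short independent proof of the power theorem announced in [S26, WY].

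**Proposition 5.** *If $Y$ is a GGC and $q\ge1$, then $Y^q$ is a GGC.*

*Proof.* By iteration we may assume $1<q<2$. We may also assume that $Y$ is not a.s. zero. Put $\phi(s)=\mathbb Ee^{-sY^q}$ and $\alpha_0=(2-q)\pi/2$.

For $|\alpha|\le\alpha_0$, there is a strictly stable variable $S_\alpha$, independent of $Y$, with characteristic function $\exp(-e^{i\alpha}y^q)$ for $y>0$. It lies in $\mathcal T_1$, because $|\alpha+(q-1)\arg z|<\pi/2$ on $\mathbb H$. So $YS_\alpha\in\mathcal T_1$, and its characteristic function is $\phi(e^{i\alpha}y^q)$.

Thus $\phi$ continues without zeros to each sector $|\arg s-\alpha|<q\pi/2$. These sectors all contain $(0,\infty)$, and they cover $\mathbb C\setminus(-\infty,0]$. With $g=-\phi'/\phi$ and $s=e^{i\alpha}z^q$, we have $\operatorname{Re}(sg(s)/z)\ge0$. The inequality is strict for $s>0$, hence everywhere.

Therefore $\theta(s)=\arg(sg(s))$, normalized to vanish on $(0,\infty)$, satisfies $|\theta(s)-\arg z|<\pi/2$. So $\theta$ is bounded and harmonic in the upper half-plane. Taking $\alpha=\alpha_0$ shows that its limit points at the negative axis lie in $[0,\pi]$. The maximum principle for bounded harmonic functions gives $0\le\theta(s)\le\arg s$.

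Hence $\operatorname{Im}g\le0$ in the upper half-plane. This is the Pick characterization of GGCs [B92, Section 3.1]. ∎

## 5. Free fields

**Theorem 6.** *If $h$ is a free field in $\mathbb R^n$, then $(e^{h_1},\dots,e^{h_n})\in\mathcal T_n$.*

The approximating densities below are of the multivariate HCM type introduced by Bondesson; see [S15]. We do not use that theory.

*Proof.* By weak closure, we may assume that $h$ has density proportional to
$$\exp\Big(-\tfrac12\sum_{0\le j<l\le n}c_{jl}(h_l-h_j)^2\Big),\qquad h_0=0,$$
with all $c_{jl}>0$.

*Step 1: approximation.* For $L\ge1$ put
$$V_L(u)=\int_{-L}^L\log\frac{\cosh((u-r)/2)}{\cosh(r/2)}\,dr,\qquad\text{so that}\qquad V_L'(u)=\log\frac{\cosh((u+L)/2)}{\cosh((u-L)/2)}.$$
For $u>0$, the derivative $V_L'(u)$ is positive and increases to $u$ as $L\to\infty$. It tends to $L$ as $u\to\infty$. So $V_L$ is even, nonnegative and asymptotically linear, and $V_L(u)\uparrow u^2/2$.

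By dominated convergence and Theorem 4(a), we may replace each $(h_l-h_j)^2/2$ by $V_L(h_l-h_j)$. Define
$$R(x_0,x)=\exp\Big(-\sum_{0\le j<l\le n}c_{jl}\int_{-L}^L\log(x_l+e^rx_j)\,dr\Big).$$
For $u=\log(x_l/x_j)$ we have
$$\cosh\frac{u-r}2=\frac{x_l+e^rx_j}{2e^{r/2}\sqrt{x_jx_l}}.$$
The density of the exponentiated vector is therefore $CR(1,x)\,x^{k-1}$, where $x^{k-1}=\prod_{l\ge1}x_l^{k_l-1}$ for suitable real $k_l$. Since $V_L\ge0$,
$$R(1,x)\,x^{k-1}\le C'\prod_{l=1}^nx_l^{-1}e^{-c_{0l}V_L(\log x_l)}.\tag{7}$$
The right side is a product of integrable functions.

*Step 2: rotation.* The function $R$ is homogeneous in $(x_0,x)$. Substituting $x\mapsto\lambda x$ with $\lambda>0$ shows that, for some real $\kappa$, the characteristic function at $y\in(0,\infty)^n$ is
$$\chi(y)=C\lambda^\kappa\int_{(0,\infty)^n}e^{i\lambda\sum_ly_lx_l}\,R(1/\lambda,x)\,x^{k-1}dx .$$
On the quadrant $\{\lambda\ne0:0\le\arg\lambda\le\pi/2\}$ the exponential has modulus at most $1$. Also $|x_l+e^r/\lambda|\ge c\,(x_l+e^r)$ there, with $c>0$ locally uniform in $\lambda$.

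So the right side is continuous on the quadrant and holomorphic in its interior. It is constant on the positive axis, hence constant by the reflection principle. At $\lambda=i$ we obtain
$$\chi(y)=C\,i^\kappa\int_{(0,\infty)^n}F(x,y)\,x^{k-1}dx,\qquad F(x,z)=e^{-\sum_lz_lx_l}\,R(-i,x).$$

*Step 3: integration.* We have $F\in\mathcal P_{2n}$. Indeed $-\partial_{z_l}F/F=x_l$, while $-\partial_{x_l}F/F$ is $z_l$ plus a positive mixture of reciprocals of numbers in $\mathbb H$.

Let $z$ range over a compact subset of $\mathbb H^n$, and let each $x_l$ range either over $(0,\infty)$ or over a compact subset of $\mathbb H$. Then
$$|x_l+e^rx_j|\ge\operatorname{Re}x_l+e^r\operatorname{Re}x_j\quad(j\ge1),\qquad|x_l-ie^r|\ge c\,(\operatorname{Re}x_l+e^r).$$
Hence $|F(x,z)|\le C''R(1,\operatorname{Re}x)$. By (7), the hypothesis of Theorem 3 holds at each stage when we integrate out $x_1,\dots,x_n$ in turn. So $\chi$ extends to a member of $\mathcal P_n$. ∎

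**Proof of Theorem C, except for the case $H>1/2$.**

(1) Combine Theorem 6 with Theorem 4(e), (c) and (d).

(2) By (1), the Riemann sums $\sum_je^{-\xi_{t_j}}(\eta_{t_{j+1}}-\eta_{t_j})$ are GGCs. They converge pathwise to the integral over $(0,T]$. Now let $T\to\infty$.

(3) For $\gamma<2$, the discrete Liouville measures converge in law to $M_\gamma$ [RV, Section 5.3]. These are the measures whose weights are positive constants times $e^{\gamma h(v)}$, where $h$ is the discrete Gaussian free field. By (1), $\int f\,dM_\gamma$ is a GGC for every nonnegative $f\in C_c(D)$.

As $\gamma\uparrow2$, the measures $M_\gamma/(2-\gamma)$ converge in probability to a positive multiple of the critical measure $M_2$ [APS, Theorem 1.1]. So the same holds for $\gamma=2$. Finally let $f\uparrow\mathbf 1_O$.

(4) Let $H\le1/2$. The covariance of $B^H$ is a multiple of the Green function of the symmetric $(1+2H)$-stable process killed at $0$ [MR, Section 4.2]. For a transient symmetric Markov process with a continuous Green function, the inverse of any finite Green matrix has nonpositive off-diagonal entries and nonnegative row sums [MR, Section 13.1]. So $B^H$ is a free field, and (1) applies to Riemann sums for $\int e^{B^H_t}\mu(dt)$. ∎

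## 6. Failure for $H>1/2$

We find $\varepsilon,a,b>0$ such that the Laplace transform $\phi$ of
$$S=ae^{B^H_\varepsilon}+be^{B^H_1}$$
has a zero in $\mathbb H$. This is impossible for an infinitely divisible law on $[0,\infty)$, so it completes the proof of Theorem C.

*Choice of $b$.* For $\tau>0$ put
$$\Lambda_\tau(\zeta)=\frac1{\sqrt{2\pi}\,\tau}\int_{\mathbb R}\exp\Big(-e^x-\frac{(x-\zeta)^2}{2\tau^2}\Big)dx .$$
This function is entire, and $|\Lambda_\tau(\zeta)|\le\exp((\operatorname{Im}\zeta)^2/2\tau^2)$. On the real line $\Lambda_1$ decreases from $1$ to $0$, so it is not the exponential of a polynomial. By Hadamard's theorem it has a zero $\zeta_0$.

The function $\operatorname{Im}(\log u-u)$ takes every real value on the line $\operatorname{Re}u=1$. We can therefore choose $u_0\in\mathbb H$ and $b>0$ with $\log(bu_0)-u_0=\zeta_0$.

*Choice of $a$.* Write $Z=B^H_\varepsilon$, $\sigma=\varepsilon^H$ and $B^H_1=\beta Z+\tau N$, where $N$ is standard normal and independent of $Z$. Since $1/2<H<1$, we have $\operatorname{Cov}(B^H_\varepsilon,B^H_1)\sim H\varepsilon$ as $\varepsilon\downarrow0$. Hence
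$$\beta\sim H\varepsilon^{1-2H}\to\infty,\qquad\beta\sigma\to0,\qquad\tau\to1 .$$
Put $a=1/(\beta\sigma^2)$.

*The zero.* For $s>0$,
$$\phi(s)=\mathbb E\big[e^{-sae^Z}\Lambda_\tau(\log(bs)+\beta Z)\big].$$
Set $s=ue^{u/\beta}$ with $u>0$, and shift $Z$ to $Z-u/\beta$ in the Gaussian integral. This gives
$$\phi(ue^{u/\beta})=\exp\Big(-au-\frac{u^2}{2\beta^2\sigma^2}\Big)J_\varepsilon(u),\tag{8}$$
where
$$J_\varepsilon(u)=\mathbb E\Big[e^{-au(e^Z-1-Z)}\,\Lambda_\tau\big(\log(bu)-u+u/\beta+\beta Z\big)\Big].$$
Since $e^Z-1-Z\ge0$, the functions $J_\varepsilon$ are holomorphic on $\mathbb H$ and locally bounded, uniformly for small $\varepsilon$. So (8) extends to the connected set
$$\{u\in\mathbb H:\ |\arg u|+|\operatorname{Im}u|/\beta<\pi/2\},$$
on which $ue^{u/\beta}\in\mathbb H$. These sets exhaust $\mathbb H$ as $\varepsilon\downarrow0$.

Now
$$a\,\mathbb E(e^Z-1-Z)=\frac{e^{\sigma^2/2}-1}{\beta\sigma^2}\to0,$$
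and $\beta Z\to0$ in probability. Therefore $J_\varepsilon(u)\to\Lambda_1(\log(bu)-u)$ locally uniformly on $\mathbb H$. The limit vanishes at $u_0$ and is not identically zero. By Hurwitz's theorem, $J_\varepsilon$ has a zero near $u_0$ for small $\varepsilon$. By (8), $\phi$ has a zero in $\mathbb H$. ∎

## 7. Proof of Theorem D

Write $\mathbb Ee^{iy\eta_1}=e^{-f(y)}$. Call a function $p$ on $(0,\infty)$ a *Rogers function* if $p(y)/y$ extends to a member of $\mathcal C_1$ (after [R]).

Exponential jumps with signed mean $1/\tau$, arriving at unit rate, contribute $y/(y+i\tau)$ to $f$. By Bernstein's theorem and the Lévy–Khintchine formula, $f(y)/y$ therefore has the form (2). So $f$ is a Rogers function. The logarithmic moment ensures that $V$ converges [BLM], and it gives
$$\int_0^1\sup_{0\le x\le y}|f(x)|\,\frac{dy}y<\infty.\tag{9}$$
The Lévy measure of $-\xi$ is $\Pi(du)=\big(\int ae^{-au}\,m(da)\big)du$, where $m$ is a measure on $(0,\infty)$ that is finite on bounded sets.

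**Step 1: a fixed-point equation.** In Steps 1 and 2, assume that $m$ is finite and that $\xi$ has no Gaussian part. Then $\xi$ is a drift $\delta t$ minus a compound Poisson process, and
$$\kappa:=\delta^{-1}\int u\,\Pi(du)<1.$$

We use the first-passage decomposition of [BLM]. Let $\bar\xi$ be the running maximum of $\xi$ and $T_x$ the first passage time above $x$. Then
$$Y_x=\int_{(0,T_x]}e^{\bar\xi_t-\xi_{t-}}\,d\eta_t$$
is a Lévy process, and $\int_{(0,T_u]}e^{-\xi_{t-}}d\eta_t=\int_0^ue^{-x}dY_x$. Let $p$ be the characteristic exponent of $Y$. Then $V$ has characteristic function
$$\chi_p(y)=\exp\Big(-\int_0^yp(x)\,\frac{dx}x\Big),\qquad y>0.$$

Per unit increase of its maximum, $\xi$ spends time $1/\delta$ at the maximum, and it jumps down from it with intensity $\Pi(du)/\delta$. The excursion started by a jump of size $u$ contributes to $Y$ an independent copy of $e^u\int_0^ue^{-x}dY_x$. Hence $p=\mathcal Kp$, where
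$$\mathcal Kp(y)=\frac1\delta\Big[f(y)+\int\Big(1-\exp\Big(-\int_0^up(ye^r)\,dr\Big)\Big)\Pi(du)\Big].$$

The map $\mathcal K$ preserves nonnegativity of the real part. On functions with nonnegative real part,
$$\sup|\mathcal Kp_1-\mathcal Kp_2|\le\kappa\sup|p_1-p_2|.$$
Since $p-f/\delta$ is bounded, the iterates $p_0=f/\delta$, $p_{n+1}=\mathcal Kp_n$ converge uniformly to $p$.

**Step 2: the iterates are Rogers functions.** Put $I_n=\int_0^1|p_n(y)|\,dy/y$, so that $I_0<\infty$ by (9). For fixed $u$, the integrand in $\mathcal Kp_n$ has modulus at most $\min\big(2,\int_0^u|p_n(ye^r)|\,dr\big)$. Splitting the $y$-integral at $e^{-u}$ gives
$$I_{n+1}\le I_0+\kappa(2+I_n).$$
So all $I_n$ are finite.

Suppose $p_n$ is a Rogers function. By Theorem 4(d), $\chi=\chi_{p_n}$ is the characteristic function of some $X\in T(\mathbb R)$. Multiply $X$ by an independent Pareto variable $e^E$, where $E$ is exponential with rate $a$. By Corollary B(1), the characteristic function of the product,
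$$\chi^{(a)}(y)=\int_0^\infty\chi(ye^u)\,ae^{-au}du,$$
extends to a member of $\mathcal P_1$. Let $g_a\in\mathcal C_1$ be its negative logarithmic derivative.

From $y\,\partial_y\chi^{(a)}=a(\chi^{(a)}-\chi)$ we get $\chi^{(a)}/\chi=a/(a+yg_a)$. Hence
$$\frac1y\Big(1-\frac{\chi^{(a)}(y)}{\chi(y)}\Big)=\frac1{y+a/g_a(y)},\tag{10}$$
where the right side is read as $0$ if $g_a\equiv0$.

The functions (10) lie in $\mathcal C_1$. They are bounded by $2$ at $y=1$, so they are locally uniformly bounded. Since
$$\delta\,p_{n+1}=f+\int\big(1-\chi^{(a)}/\chi\big)\,m(da),$$
$p_{n+1}$ is a Rogers function. By normality, so is the limit $p$. Thus $\chi_p$ extends to a member of $\mathcal P_1$, and $V\in T(\mathbb R)$.

**Step 3: the general case.** Let $\xi$ have mean $\mu>0$ and Gaussian variance $\sigma^2$. Let $\xi^n$ have mean $\mu$, no Gaussian part, and mixing measure
$$m|_{(0,n]}+\tfrac12\sigma^2n^2\delta_n .$$
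Steps 1 and 2 apply to $\xi^n$, so the corresponding integrals $V_n$ lie in $T(\mathbb R)$. The characteristic exponents converge, so $\xi^n\to\xi$ in law in the Skorokhod space.

We can write $\xi^n_t=\mu t+N_t+M^n_t$. Here $N$ is the centred Lévy process corresponding to $m|_{(0,1]}$, and the $M^n$ are centred Lévy processes with variances bounded in $n$. The strong law for $N$, and Kolmogorov's inequality for $M^n$ on dyadic intervals, give
$$\lim_{T\to\infty}\ \sup_n\ \mathbb P\big(\xi^n_t<\mu t/2\text{ for some }t\ge T\big)=0 .$$
The same holds for $\xi$. Conditioning on $\xi^n$,
$$\mathbb Ee^{iyV_n}=\mathbb E\exp\Big(-\int_0^\infty f(ye^{-\xi^n_t})\,dt\Big).$$
By (9), the integral over $[T,\infty)$ tends to $0$ in probability as $T\to\infty$, uniformly in $n$. The integral over $[0,T]$ is a continuous functional of the path, and the exponential has modulus at most $1$.

Hence $V_n\to V$ in law, and $V\in T(\mathbb R)$. If $\eta$ is a subordinator, then $V\ge0$, so $V$ is a GGC. ∎

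## References

[AKQ] T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension 1+1, *Ann. Probab.* 42 (2014).

[APS] J. Aru, E. Powell, A. Sepúlveda, Critical Liouville measure as a limit of subcritical measures, *Electron. Commun. Probab.* 24 (2019).

[B92] L. Bondesson, *Generalized Gamma Convolutions and Related Classes of Distributions and Densities*, Lecture Notes in Statistics 76, Springer, 1992.

[B15] L. Bondesson, A class of probability distributions that is closed with respect to addition as well as multiplication of independent random variables, *J. Theoret. Probab.* 28 (2015), 1063–1081.

[BB] A. Behme, L. Bondesson, A class of scale mixtures of gamma(k)-distributions that are generalized gamma convolutions, *Bernoulli* 23 (2017).

[BLM] J. Bertoin, A. Lindner, R. Maller, On continuity properties of the law of integrals of Lévy processes, *Séminaire de Probabilités XLI* (2008), 137–159.

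[BMMS] A. Behme, M. Maejima, M. Matsui, N. Sakuma, Distributions of exponential integrals of independent increment processes related to generalized gamma convolutions, *Bernoulli* 18 (2012), 1172–1187.

[BMS] O. E. Barndorff-Nielsen, M. Maejima, K. Sato, Some classes of multivariate infinitely divisible distributions admitting stochastic integral representations, *Bernoulli* 12 (2006).

[CSZ17] F. Caravenna, R. Sun, N. Zygouras, Polynomial chaos and scaling limits of disordered systems, *J. Eur. Math. Soc.* 19 (2017).

[CSZ23] F. Caravenna, R. Sun, N. Zygouras, The critical 2d stochastic heat flow, *Invent. Math.* 233 (2023).

[K] T. K. Kloster, A characterization and closure property of Thorin's class, arXiv:2611.01058.

[MR] M. B. Marcus, J. Rosen, *Markov Processes, Gaussian Processes, and Local Times*, Cambridge University Press, 2006.

[R] L. C. G. Rogers, Wiener–Hopf factorization of diffusions and Lévy processes, *Proc. London Math. Soc.* 47 (1983).

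[RV] R. Rhodes, V. Vargas, Gaussian multiplicative chaos and applications: a review, *Probab. Surv.* 11 (2014); arXiv:1305.6221.

[RZ] G. Remy, T. Zhu, The distribution of Gaussian multiplicative chaos on the unit interval, arXiv:1804.02942.

[Sa] K. Sato, *Lévy Processes and Infinitely Divisible Distributions*, Cambridge University Press, 1999.

[S15] T. Sjödin, On multivariate hyperbolically completely monotone densities and their Laplace transforms, arXiv:1503.02491.

[S26] T. Sjödin, The power problem for generalized gamma convolutions (GGC) and related questions, arXiv:2601.04038.

[WY] M. Wang, S. Yin, Powers of generalized gamma convolutions, arXiv:2609.26558.
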